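\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Con}[Thm]{Construction}
\newtheorem{Setup}[Thm]{Setup}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\KV}{K_0(\mathrm{Var}_k)}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Mat}{\mathrm{Mat}}
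\newcommand{\res}{\widetilde\kappa}
\DeclareMathOperator{\Spec}{Spec}

\title{\textsc{Varieties that cannot be cut and pasted\\ from ones that lift}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We show that the Grothendieck ring of varieties in characteristic $p$ is not generated by the smooth proper varieties that lift to characteristic $0$. In every dimension $d\geq2$, there is a smooth projective variety whose class is not even integral over the subring generated by the liftable varieties and all varieties of smaller dimension. The obstruction is a motivic measure that records the algebraic relations among the maps to a curve of higher genus. We construct it without resolution of singularities, using sheaves on Berkovich spaces.
\end{abstract}

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. The \emph{Grothendieck ring} $\KV$ is generated by the classes $[X]$ of reduced separated $k$-schemes of finite type, subject to $[X]=[Z]+[X\setminus Z]$ for $Z\subseteq X$ closed. A \emph{motivic measure} is a ring homomorphism out of $\KV$. We say that a smooth proper variety $Y$ \emph{lifts} if, for some algebraically closed extension $k'$ of $k$, the variety $Y_{k'}$ is the special fibre of a smooth proper scheme over a DVR of characteristic $0$.

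It has been known since Serre \cite{Serre} that some varieties do not lift. To compute a motivic measure, however, one does not need to lift the variety itself. It is enough to write its class in terms of varieties that lift. Let $\Lambda\subseteq\KV$ be the subring that these generate. It contains $\LL=[\A^1]$ and the classes of all curves, abelian varieties, and smooth complete intersections. The lifting problem then takes the following form.

\begin{question}\label{Q}
Does the class of every smooth projective variety lie in $\Lambda$?
\end{question}

We do not know a printed source for this question, nor any earlier example of a class outside $\Lambda$. We show that the answer is no, and that new counterexamples appear in every dimension.

\begin{thm}\label{thm main}
For every $d\geq2$, there are a smooth projective variety $X$ of dimension $d$, defined over $\bar\F_p$, and a ring homomorphism $\nu\colon\KV\to\Z[z]$ such that:
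\begin{enumerate}
\item $\nu([Y])=1$ if $Y$ is a smooth proper variety that lifts, or more generally is rationally dominated by one that lifts;
\item $\nu([W])\in\Z$ for every variety $W$ of dimension less than $d$;
\item $\nu([X])=z^m$ for some $m>0$.
\end{enumerate}
In particular, if $\Lambda_d$ is the subring generated by $\Lambda$ and all varieties of dimension less than $d$, then $[X]$ is not integral over $\Lambda_d$, and no nonzero multiple of $[X]$ lies in $\Lambda_d+\LL\cdot\KV$.
\end{thm}

The bound $d\geq2$ is optimal, because every class of dimension at most $1$ lies in $\Lambda$.

Non-liftability by itself says little about Question \ref{Q}. The blowups of $\PP^3$ constructed by Achinger and Zdanowicz \cite{AZ} do not lift, but their classes are polynomials in $\LL$. Hu and Zhang \cite{HZ} recently found a variety whose $\ell$-adic cohomology ring is not defined over $\Q$; its class is a polynomial in $\LL$ and the class of an elliptic curve. Nor does one expect to find new motives among non-liftable varieties: over $\bar\F_p$, the Tate conjecture implies that all motives are generated by those of abelian varieties \cite[Rmk.~2.7]{Milne}.

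The closest earlier result is due to van Dobben de Bruyn \cite{vDdB}, who constructed a surface that is not rationally dominated by any variety that lifts. A relation in $\KV$ does not come with a dominant map, and it may pass through singular varieties of arbitrarily large dimension. In characteristic $0$, the theorem of Larsen and Lunts \cite{LL} extracts birational information from such a relation. Its proof uses resolution of singularities and weak factorisation, which are not known in general in characteristic $p$. Most of our work goes into finding a substitute.

\subsection*{Outline of the proof}

Fix a curve $C$ of genus at least $2$ defined over $\F_p$. Up to Frobenius, a smooth proper variety $Y$ has finitely many nonconstant maps to $C$. Call a set $I$ of them independent if $Y\to C^I$ is surjective. This defines a matroid $M(Y)$. Write $\Mat$ for the monoid of isomorphism classes of finite matroids under direct sum.

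\begin{thm}\label{thm measure}
There is a ring homomorphism $\KV\to\Z[\Mat]$ that takes the class of every smooth proper variety $Y$ to $[M(Y)]$.
\end{thm}

Theorem \ref{Thm measure} is a finer version, which remembers the image of $Y$ in a power of $C$. To prove it, we give $k$ the trivial absolute value, and attach to any variety $X$ a sheaf on its Berkovich space $X\an$. The stalks are spanned by the tuples of points of $C$, with values in the residue field of a valuation, that satisfy prescribed relations. The compactly supported Euler characteristic of such a sheaf is additive, provided that it exists.

By de Jong's theorem on Galois alterations, it is enough to compute the cohomology for a quotient $Y/G$ of a smooth projective variety. Such a quotient can have wild singularities, but its Berkovich space inherits a contraction from $Y\an$, which moves a point through the generic points of larger and larger balls. This contraction is due to Berkovich \cite{Ber99} and Thuillier \cite{Thu}. Our main observation is that a map to $C$ can die along the way, but cannot be born before the last moment (Proposition \ref{Prop monotone}). Every map that does not come from $Y/G$ itself therefore lives on a half-open interval, and contributes nothing.

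The second ingredient restricts the matroids of liftable varieties.

\begin{thm}\label{thm matroid}
If $Y$ is a smooth proper variety that lifts, then $M(Y)$ is representable over a field of characteristic $0$.
\end{thm}

We deduce this from the theorem of \cite{vDdB} that fibrations over curves of higher genus lift along with the variety. For $d\geq3$, Theorem \ref{thm main} follows by placing the points of $\PP^{d-1}(\F_p)$ inside $M(X)$. The use of finite projective planes to obstruct lifting is classical; see for instance \cite{Vakil} and \cite{AZ}. Matroids of rank $2$ carry no obstruction, so for $d=2$ we apply the finer measure to the surface of \cite{vDdB}.

\subsection*{Structure of the paper}

Section \ref{Sec conf} introduces the monoid in which the measure takes its values. We define the sheaves in Section \ref{Sec sheaf}, compute their cohomology on quotients in Section \ref{Sec flow}, and prove Theorem \ref{thm measure} in Section \ref{Sec measure}. Lifting enters only in Section \ref{Sec lift}, where we prove Theorem \ref{thm matroid}. Section \ref{Sec examples} contains the examples and the proof of Theorem \ref{thm main}.

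\subsection*{Notation}

Schemes over $k$ are reduced, separated, and of finite type, and a \emph{variety} is an integral one. If $Y$ is a smooth variety and $C$ is a smooth projective curve of positive genus, then every rational map $Y\dashrightarrow C$ is a morphism, by Weil's extension theorem for the Jacobian of $C$. We use this without further comment.

Cohomology means sheaf cohomology of topological spaces. For proper base change and cohomology with compact supports on locally compact Hausdorff spaces, see \cite[Ch.~II]{KS}. If $I$ is an open subset of a space, then $\Q_I$ is the constant sheaf on $I$ extended by zero.

We use de Jong's theorem in the following form \cite[Thm.~7.3]{dJ}: for every finitely generated extension $K$ of $k$, there are a smooth projective variety $Y$ and a finite group $G$ acting on it such that $k(Y)^G$ is a finite purely inseparable extension of $K$.

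\section{Configurations of maps to a curve}\label{Sec conf}

We first organise the maps from a variety to a fixed curve into a finite object.

\begin{Setup}\label{Setup}
Fix a smooth projective curve $C\subseteq\PP^N_k$ of genus at least $2$, defined over $\F_p$. Let $F\colon C\to C$ be the $k$-morphism raising the coordinates to the $p$-th power. It is a universal homeomorphism. Hence, for a finite set $S$, every $e\in\Z^S$ defines a homeomorphism $F^e$ of $C^S$, which preserves dimensions.
\end{Setup}

For a field extension $E$ of $k$, call $a,b\in C(E)$ equivalent if $F^ia=F^jb$ for some $i,j\geq0$. Write $\overline C(E)$ for the set of equivalence classes, and $P(E)\subseteq\overline C(E)$ for the classes of points outside $C(k)$. If $E\subseteq E'$, then $\overline C(E)\to\overline C(E')$ is injective, and it is bijective if the extension is purely inseparable.

The \emph{locus} $Z(a)\subseteq C^S$ of a tuple $a\in C(E)^S$ is the closure of the image of $\Spec E\to C^S$. It does not change if $E$ is enlarged. Replacing the entries of $a$ by equivalent ones replaces $Z(a)$ by $F^eZ(a)$ for some $e\in\Z^S$.

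\begin{Def}
A \emph{configuration} is a finite set $S$ together with an irreducible closed subset $T\subseteq C^S$, such that
\begin{itemize}
\item $T$ surjects onto each factor, and
\item the projection of $T$ to two distinct factors is never of the form $F^e\Delta$, where $\Delta\subseteq C^2$ is the diagonal.
\end{itemize}
Two configurations $(S,T)$ and $(S',T')$ are \emph{isomorphic} if some bijection $S\to S'$ carries $T$ to $F^eT'$ for some $e$. The isomorphism classes form a commutative monoid $\Conf$, with product $(S\amalg S',T\times T')$.

The \emph{matroid} of $(S,T)$ has ground set $S$, and $I\subseteq S$ is independent if $T\to C^I$ is surjective. This gives a homomorphism $\Conf\to\Mat$. We call a configuration \emph{connected} if its matroid is nonempty and is not a direct sum of two nonempty matroids.
\end{Def}

The two conditions say that the coordinates of the generic point of $T$ are nonconstant and pairwise inequivalent.

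\begin{Lemma}\label{Lem finite}
If $K$ is finitely generated over $k$, then $P(K)$ is finite.
\end{Lemma}

\begin{proof}
Enlarging $K$, we may assume that $K=k(Y)$ with $Y$ smooth and projective of positive dimension. Let $B\subseteq Y$ be a smooth connected curve that is a complete intersection of very ample divisors. A morphism from $Y$ to a projective variety that is constant on $B$ is constant. Otherwise, the preimage of a general hyperplane would be a nonempty divisor disjoint from $B$.

Apply this to a morphism $a\colon Y\to C$, and to the difference of $F^ia$ and $F^jb$ in the Jacobian of $C$. It follows that restriction defines an injection $P(K)\to P(k(B))$. Every class in $P(k(B))$ contains a separable morphism $B\to C$. There are finitely many of these by the theorem of de Franchis, which holds in all characteristics \cite{Samuel}.
\end{proof}

\begin{Def}
For $K$ finitely generated over $k$, let $\Gamma(K)\in\Conf$ be the configuration with $S=P(K)$ whose subset $T\subseteq C^S$ is the locus of a system of representatives. For a variety $X$, put $\Gamma(X)=\Gamma(k(X))$, and let $M(X)$ be its matroid.
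\end{Def}

\begin{Lemma}\label{Lem product}
Let $Y$ and $Y'$ be smooth projective varieties with actions of finite groups $G$ and $G'$. Then $\Gamma(Y/G\times Y'/G')=\Gamma(Y/G)\cdot\Gamma(Y'/G')$.
\end{Lemma}

\begin{proof}
It suffices to show that every morphism $a\colon Y\times Y'\to C$ factors through a projection. Embed $C$ in its Jacobian. By the rigidity lemma, we have $a(y,y')=a_1(y)+a_2(y')$. If $a_1$ is nonconstant, then $a_1(Y)+a_2(y')=C$ for all $y'$. Only finitely many translations preserve $C$, so $a_2$ is constant.
\end{proof}

We will recover a configuration from the number of its subconfigurations of each type.

\begin{Def}\label{Def count}
Let $T\subseteq C^r$ be a configuration on $\{1,\ldots,r\}$, where $r\geq0$. A tuple in $\overline C(E)^r$ has \emph{type $T$} if the locus of a representative is $F^eT$ for some $e\in\Z^r$. Write $P_T(E)$ for the set of these tuples.

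For a configuration $\Gamma=(S,T')$, let $n_T(\Gamma)$ be the number of maps $\sigma\colon\{1,\ldots,r\}\to S$ such that the induced map $C^S\to C^r$ takes $T'$ onto $F^eT$ for some $e$. Thus
\[
n_T(\Gamma(K))=|P_T(K)|.
\]
\end{Def}

\begin{Lemma}\label{Lem count}
\leavevmode
\begin{enumerate}
\item The additive map $\Z[\Conf]\to\prod_T\Z$ given by the functions $n_T$ is injective.
\item If $T$ is connected, then $n_T(\Gamma\cdot\Gamma')=n_T(\Gamma)+n_T(\Gamma')$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Every map $\sigma$ counted by $n_T$ is injective, because no projection of $T$ to two factors has the form $F^e\Delta$. Given a nonzero element of $\Z[\Conf]$, choose a configuration $T$ in its support whose ground set has the largest size. If $\Gamma$ is in the support, then $n_T(\Gamma)>0$ exactly when $\Gamma\cong T$. So $n_T$ does not vanish on the given element, which proves (1).

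For (2), suppose that the image of $\sigma$ meets the ground sets of both $\Gamma$ and $\Gamma'$. Then the resulting subset of $C^r$ is a product along a nontrivial partition of $\{1,\ldots,r\}$, so its matroid is not connected.
\end{proof}

\section{Sheaves on Berkovich spaces}\label{Sec sheaf}

Give $k$ the trivial absolute value. For a $k$-scheme $X$, a point $x\in X\an$ consists of a point of $X$ and an absolute value on its residue field $\kappa(x)$ that is trivial on $k$. Write $\res(x)$ for the residue field of the valued field $\kappa(x)$. If $U\subseteq X$ is an affine open, then $U\an$ is open in $X\an$, and it has the weakest topology making $x\mapsto|f(x)|$ continuous for all $f\in\mathcal O(U)$. The space $X\an$ is locally compact and Hausdorff, and it is compact if $X$ is proper \cite[\S3.5]{Ber90}.

\begin{Con}\label{Con sheaf}
Let $f=(f_0,\ldots,f_N)$ be regular functions on an open $U\subseteq X$, and put $\|f(x)\|=\max_i|f_i(x)|$. Wherever $\|f(x)\|\neq0$, the point $(f_0(x):\ldots:f_N(x))$ has a reduction
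\[
s_f(x)\in\PP^N(\res(x)).
\]
A homogeneous polynomial $g$ over $k$ vanishes at $s_f(x)$ if and only if
\begin{equation}\label{Eq open}
|g(f(x))|<\|f(x)\|^{\deg g}.
\end{equation}
This is an open condition on $x$. The same holds for multihomogeneous polynomials in several tuples $f$. In particular:
\begin{itemize}
\item the set $W_f$ of points where $s_f(x)$ is defined and lies on $C$ is open;
\item the set of points where $s_f(x)=s_{f'}(x)$ is open.
\end{itemize}
Every element of $C(\res(x))$ has the form $s_f(x)$, as one sees by lifting its coordinates. Hence the $s_f$, defined on the $W_f$, are the local sections of a sheaf of sets $\mathscr C_X$ on $X\an$ with stalks $C(\res(x))$.

Since $F\circ s_f=s_{f^p}$, the map $F$ is an endomorphism of $\mathscr C_X$. Let $\overline{\mathscr C}_X$ be the quotient sheaf with stalks $\overline C(\res(x))$.
\end{Con}

Let $T\subseteq C^r$ be a configuration. By (\ref{Eq open}), if $a$ is a local section of $\mathscr C_X^r$, then $Z(a(x'))\subseteq Z(a(x))$ for all $x'$ near $x$. So there are subsheaves
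\[
\overline{\mathscr C}_X^{<T}\subseteq\overline{\mathscr C}_X^{\leq T}\subseteq\overline{\mathscr C}_X^{\,r}.
\]
The middle one consists of the tuples whose locus is contained in some $F^eT$, and the left one of those whose locus is properly contained in some $F^eT$. For dimension reasons, a tuple lies in the middle one and not in the left one exactly when it has type $T$.

\begin{Def}
Let $\mathscr F_T=\mathscr F_{T,X}$ be the sheaf of $\Q$-vector spaces
\[
\Q\big[\overline{\mathscr C}_X^{\leq T}\big]\big/\Q\big[\overline{\mathscr C}_X^{<T}\big]
\]
on $X\an$. Its stalk at $x$ is the vector space with basis $P_T(\res(x))$.
\end{Def}

\begin{Rmk}
For $r=0$ this is the constant sheaf $\Q$, whose cohomology was studied by Berkovich \cite{Ber00}. For $r>0$ the sheaf can be large. For example, if $T=C$ and $X=\PP^2$, then every plane curve whose normalisation maps onto $C$ gives a nonzero stalk.
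\end{Rmk}

Call a morphism $V\to U$ of affine $k$-schemes a \emph{root cover} if $\mathcal O(V)^{p^n}\subseteq\mathcal O(U)\subseteq\mathcal O(V)$ for some $n$.

\begin{Lemma}\label{Lem formal}
\leavevmode
\begin{enumerate}
\item If $Z\subseteq X$ is closed with complement $U$, there is a long exact sequence
\[
\ldots\to H^i_c(U\an,\mathscr F_T)\to H^i_c(X\an,\mathscr F_T)\to H^i_c(Z\an,\mathscr F_T)\to\ldots.
\]
\item If $V\to U$ is a root cover, then $H^*_c(U\an,\mathscr F_T)\cong H^*_c(V\an,\mathscr F_T)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A morphism $\phi\colon X'\to X$ induces a map $\phi^{-1}\mathscr F_{T,X}\to\mathscr F_{T,X'}$, by pulling back the functions $f_i$. It is an isomorphism if all extensions $\res(\phi(x'))\subseteq\res(x')$ are purely inseparable. This applies to immersions and to root covers.

Now (1) follows because $Z\an$ is closed in $X\an$ with complement $U\an$. For (2), the map $V\an\to U\an$ is a homeomorphism, with inverse given by $|f|=|f^{p^n}|^{1/p^n}$.
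\end{proof}

\section{Quotients of smooth varieties}\label{Sec flow}

In this section, $Y$ is a smooth proper variety of dimension $n$ with an action of a finite group $G$. If $G$ is nontrivial, we assume that $Y$ is projective. Put $Q=Y/G$, and write $\eta$ for the trivial absolute value on the function field of $Y$ or of $Q$. Our goal is the following.

\begin{Thm}\label{Thm cohomology}
For every configuration $T$, we have $H^i(Q\an,\mathscr F_T)=0$ for $i>0$, and
\[
H^0(Q\an,\mathscr F_T)\cong\Q\big[P_T(k(Q))\big].
\]
\end{Thm}

The proof is given after Proposition \ref{Prop monotone}. We need two standard facts about finite quotients and normal extensions of valued fields \cite[Ch.~V, \S2 and Ch.~VI, \S8]{Bou}:
\begin{itemize}
\item the map $Y\an\to Q\an$ is surjective, and its fibres are the $G$-orbits;
\item if $x\in Y\an$ has image $y$ and stabiliser $G_x$, then $\res(x)^{G_x}$ is purely inseparable over $\res(y)$.
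\end{itemize}

We start by recalling the contraction of $Y\an$ from \cite{Ber99} and \cite{Thu}, in the explicit form that we need.

\begin{Con}
Let $U\subseteq Y$ be a nonempty affine open with \'etale coordinates $z_1,\ldots,z_n$. Taylor expansion is the unique $k$-algebra homomorphism
\[
\mathcal O(U)\to\mathcal O(U)[[u_1,\ldots,u_n]],\qquad f\mapsto\sum_\alpha(\partial_\alpha f)\,u^\alpha
\]
that is the identity modulo $(u)$ and takes $z_i$ to $z_i+u_i$. The operators $\partial_\alpha$ satisfy
\begin{equation}\label{Eq Hasse}
\partial_\beta\partial_\alpha=\binom{\alpha+\beta}{\alpha}\partial_{\alpha+\beta}.
\end{equation}
Let $U^\circ\subseteq U\an$ be the compact set of points $x$ with $|f(x)|\leq1$ for all $f\in\mathcal O(U)$. These are the points whose centre on $Y$ lies in $U$. Since $Y$ is proper, finitely many sets $U^\circ$ cover $Y\an$. For $x\in U^\circ$ and $t\in[0,1]$, define $x_t$ by
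\begin{equation}\label{Eq flow}
|f(x_t)|=\sup_\alpha|\partial_\alpha f(x)|\,t^{|\alpha|},\qquad f\in\mathcal O(U),
\end{equation}
with the convention $0^0=1$.
\end{Con}

\begin{Lemma}\label{Lem flow}
Formula \textup{(\ref{Eq flow})} defines a continuous $G$-equivariant map $Y\an\times[0,1]\to Y\an$. It satisfies $x_0=x$, $x_1=\eta$, and $(x_s)_t=x_t$ for $s\leq t$. For $t>0$, the point $x_t$ lies over the generic point of $Y$.
\end{Lemma}

\begin{proof}
Let $f\in\mathcal O(U)$ be nonzero. Its Taylor series at each closed point is nonzero, so the $\partial_\alpha f$ generate the unit ideal. Choose $m$ such that those with $|\alpha|\leq m$ already do. For every $x\in U^\circ$, one of these has absolute value $1$ at $x$, while the terms of (\ref{Eq flow}) with $|\alpha|>m$ are at most $t^m$. So (\ref{Eq flow}) is a maximum over the finite set $|\alpha|\leq m$. It is therefore continuous in $(x,t)$, positive for $t>0$, and equal to $1$ for $t=1$.

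For $t<1$, formula (\ref{Eq flow}) is the Gauss norm of radius $t$ of a power series with bounded coefficients, so it is multiplicative. Hence $x_t\in U^\circ$ for all $t$.

The formula is compatible with shrinking $U$. The ring $\mathcal O(U)[[u]]$ is the completion of $U\times U$ along the diagonal, so a change of coordinates acts on it by an $\mathcal O(U)$-algebra automorphism preserving $(u)$. Neither this automorphism nor its inverse increases the Gauss norm at $x$, so $x_t$ does not depend on the coordinates. The maps on the closed sets $U^\circ\times[0,1]$ therefore glue, and the result commutes with all automorphisms of $Y$.

Finally, (\ref{Eq Hasse}) gives
\[
|f((x_s)_t)|=\sup_{\alpha,\beta}\left|\binom{\alpha+\beta}{\alpha}\partial_{\alpha+\beta}f(x)\right|s^{|\beta|}t^{|\alpha|}.
\]
For $s\leq t$ each term is at most $|f(x_t)|$, and the terms with $\beta=0$ attain this value.
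\end{proof}

We now follow the sheaves along one path of this contraction.

\begin{Setup}\label{Setup path}
Fix $x\in U^\circ$. Choose a complete algebraically closed valued extension $L$ of $\kappa(x)$ with value group $\R_{>0}$, and let $\widetilde L$ be its residue field. For $f\in\mathcal O(U)$, write
\[
\theta f=\sum_\alpha\partial_\alpha f(x)\,u^\alpha\in L[[u]].
\]
For $t\in[0,1)$, write $\|\cdot\|_t$ for the Gauss norm of radius $t$. On a fixed series with bounded coefficients, it is a continuous function of $t$.

For $0<t<1$, choose $\lambda\in L$ with $|\lambda|=t$. Then $\theta$ embeds $\kappa(x_t)$ isometrically in the fraction field of the Tate algebra $L\langle u/\lambda\rangle$. The residue field of the latter is purely transcendental over $\widetilde L$. Since $C$ has positive genus, all points of $C$ over this residue field are defined over $\widetilde L$. We obtain injections
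\begin{equation}\label{Eq injection}
C(\res(x_t))\hookrightarrow C(\widetilde L),\qquad t\in[0,1),
\end{equation}
where for $t=0$ we use the inclusion $\kappa(x)\subseteq L$.
\end{Setup}

\begin{Lemma}\label{Lem monotone}
The maps \textup{(\ref{Eq injection})} identify the pullback of $\mathscr C_Y$ along $t\mapsto x_t$ with a subsheaf of the constant sheaf $C(\widetilde L)$ on $[0,1)$. For $s\leq t$, its stalk at $t$ is contained in its stalk at $s$.
\end{Lemma}

\begin{proof}
Let $\tau=s_f(x_t)$ be an element of the stalk at $t$. Multiplying by a common denominator that does not vanish at $x_t$, we may assume that all $f_i$ lie in $\mathcal O(U)$. After renumbering the coordinates, the image of $\tau$ in $C(\widetilde L)$ is the reduction of a point $(1:c_1:\ldots:c_N)$, with $c_i\in L$ and $|c_i|\leq1$. This says precisely that
\begin{equation}\label{Eq close}
\|\theta f_i-c_i\,\theta f_0\|_t<\|\theta f_0\|_t\qquad\text{for }i=1,\ldots,N.
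\end{equation}
These inequalities persist when $t$ is varied slightly. So the image of a local section in $C(\widetilde L)$ is locally constant, which proves the first statement.

For the second, we may assume $t>0$. Choose $\alpha$ with $|\partial_\alpha f_0(x)|\,t^{|\alpha|}=\|\theta f_0\|_t$, and put $h_i=\partial_\alpha f_i$. For $s\leq t$, equations (\ref{Eq Hasse}) and (\ref{Eq close}) give
\begin{align*}
\|\theta h_i-c_i\,\theta h_0\|_s
&\leq\sup_\beta\big|\partial_{\alpha+\beta}f_i(x)-c_i\,\partial_{\alpha+\beta}f_0(x)\big|\,t^{|\beta|}\\
&\leq t^{-|\alpha|}\,\|\theta f_i-c_i\,\theta f_0\|_t\\
&<|h_0(x)|\leq\|\theta h_0\|_s.
\end{align*}
Thus $s_h(x_s)\in\PP^N(\res(x_s))$ is defined, and after extension of the field it equals the reduction of $(1:c_1:\ldots:c_N)$. In particular it lies on $C$, and it has the same image in $C(\widetilde L)$ as $\tau$.
\end{proof}

The functions $h_i$ need not be $G$-invariant when the $f_i$ are. The conclusion nevertheless descends to the quotient, up to Frobenius.

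\begin{Prop}\label{Prop monotone}
Let $y_t\in Q\an$ be the image of $x_t$. The pullback of $\overline{\mathscr C}_Q$ along $t\mapsto y_t$ is a subsheaf of the constant sheaf $\overline C(\widetilde L)$ on $[0,1)$. For $s\leq t$, its stalk at $t$ is contained in its stalk at $s$.
\end{Prop}

\begin{proof}
The pullback of $\mathscr C_Q$ to $Y\an$ is a subsheaf of $\mathscr C_Y$, and equivalence of points can be tested after a field extension. So the first statement follows from Lemma \ref{Lem monotone}.

Let $\tau\in C(\res(y_t))$ and $s\leq t$. Let $\mathscr G$ be the pullback of $\mathscr C_Y$ to the interval $[s,t]$. By Lemma \ref{Lem monotone}, the element $\tau$ extends to a section $\sigma$ of $\mathscr G$. Let $g\in G$ fix $x_s$. By Lemma \ref{Lem flow}, it fixes $x_{t'}=(x_s)_{t'}$ for all $t'\in[s,t]$, so it acts on $\mathscr G$. The sections $\sigma$ and $g\sigma$ agree at $t$, because $\tau$ is defined over $\res(y_t)$. Since $\mathscr G$ is a subsheaf of a constant sheaf on an interval, they agree everywhere.

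Hence $\sigma(s)$ is defined over the subfield of $\res(x_s)$ fixed by the stabiliser of $x_s$. This field is purely inseparable over $\res(y_s)$, so $\sigma(s)$ is equivalent to a point of $C(\res(y_s))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm cohomology}]
Write $\mathscr F=\mathscr F_T$. The map $Y\an\times[0,1]\to Q\an\times[0,1]$ is a continuous surjection of compact Hausdorff spaces, hence a quotient map. So Lemma \ref{Lem flow} gives a homotopy
\[
h\colon Q\an\times[0,1]\to Q\an
\]
from the identity $h_0$ to the constant map $h_1$ with value $\eta$.

Fix $y\in Q\an$, choose $x$ above it, and let $\mathscr H$ be the restriction of $h^{-1}\mathscr F$ to $\{y\}\times[0,1]$. For $\tau\in\overline C(\widetilde L)^r$, let $I_\tau$ be the set of $t\in[0,1)$ such that $\tau$ comes from $\overline C(\res(y_t))^r$. By Proposition \ref{Prop monotone}, this set is empty or has the form $[0,b)$ with $0<b\leq1$. The locus of a tuple can be computed after any field extension, so
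\[
\mathscr H|_{[0,1)}\cong\bigoplus_{\tau\in P_T(\widetilde L)}\Q_{I_\tau}.
\]
The sheaf $\Q_{[0,b)}$ on $[0,1]$ has no cohomology, since restriction from $[0,1]$ to $[b,1]$ is an isomorphism on cohomology with constant coefficients. Cohomology of a compact Hausdorff space commutes with direct sums. So the kernel of the map from $\mathscr H$ to its skyscraper quotient at $1$ has no cohomology, and
\[
H^*([0,1],\mathscr H)\xrightarrow{\ \sim\ }H^*(\{1\},\mathscr H).
\]
By proper base change for the projection $Q\an\times[0,1]\to Q\an$, restriction to $Q\an\times\{1\}$ is therefore an isomorphism
\[
H^*\big(Q\an\times[0,1],h^{-1}\mathscr F\big)\xrightarrow{\ \sim\ }H^*\big(Q\an,h_1^{-1}\mathscr F\big).
\]
The pullback $h^*$ on $H^*(Q\an,\mathscr F)$ is injective, because restriction to $Q\an\times\{0\}$ is a left inverse. It follows that $h_1^*$ is injective. But $h_1$ factors through the point $\eta$. Hence $H^i(Q\an,\mathscr F)=0$ for $i>0$, and the map
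\[
H^0(Q\an,\mathscr F)\to\mathscr F_\eta=\Q[P_T(k(Q))]
\]
is injective.

It remains to prove surjectivity. An element of $P_T(k(Q))$ is represented by a $G$-invariant rational map $Y\dashrightarrow C^r$. This is a morphism, and it descends to a morphism $Q\to C^r$ with image $F^eT$ for some $e$. Taking reductions gives a global section of $\overline{\mathscr C}_Q^{\leq T}$ with the required value at $\eta$.
\end{proof}

\section{The motivic measure}\label{Sec measure}

We pass from quotients to all varieties by induction on the dimension. Call $Y/G$ a \emph{standard quotient} if $Y$ is a smooth projective variety and $G$ is a finite group acting on it. Let $\mathfrak r\subseteq\KV$ be the subgroup generated by the elements $[V]-[U]$ for root covers $V\to U$. It is an ideal, because affine varieties generate $\KV$ as a group, and the product of a root cover with an affine variety is a root cover.

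\begin{Lemma}\label{Lem induction}
Let $X$ be a $k$-scheme of dimension at most $d$.
\begin{enumerate}
\item For every configuration $T$, the total cohomology $H^*_c(X\an,\mathscr F_T)$ is finite-dimensional.
\item Modulo $\mathfrak r$, the class $[X]$ is a $\Z$-linear combination of standard quotients of dimension at most $d$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Both statements hold for the empty scheme. By induction on $d$ and Lemma \ref{Lem formal}(1), neither is affected by adding or removing a closed subset of dimension less than $d$. So we may assume that $X$ is a smooth affine variety of dimension $d$.

By de Jong's theorem, there is a standard quotient $Q$ such that $k(Q)$ is a finite purely inseparable extension of $k(X)$. The normalisation $V$ of $X$ in $k(Q)$ is a root cover of $X$. By Lemma \ref{Lem formal}(2), we may replace $X$ by $V$. Since $V$ and $Q$ are birational, we may then replace $V$ by $Q$. Now (1) follows from Theorem \ref{Thm cohomology} and Lemma \ref{Lem finite}, and (2) is trivial.
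\end{proof}

\begin{Thm}\label{Thm measure}
There is a ring homomorphism $\mu\colon\KV\to\Z[\Conf]$ such that $\mu([X])=[\Gamma(X)]$ whenever $X$ is a smooth proper variety or a standard quotient. For any $k$-scheme $W$, every configuration $(S,T')$ occurring in $\mu([W])$ satisfies $\dim T'\leq\dim W$.
\end{Thm}

\begin{proof}
By Lemma \ref{Lem induction}(1) and Lemma \ref{Lem formal}, the formula
\[
\chi_T(X)=\sum_i(-1)^i\dim H^i_c(X\an,\mathscr F_T)
\]
defines an additive map $\chi_T\colon\KV\to\Z$ that kills $\mathfrak r$. If $X$ is smooth and proper or is a standard quotient, then Theorem \ref{Thm cohomology} gives $\chi_T(X)=n_T(\Gamma(X))$.

By Lemma \ref{Lem count}(1), we may view $\Z[\Conf]$ as a subgroup of $\prod_T\Z$. By Lemma \ref{Lem induction}(2), the map $(\chi_T)_T$ lands in this subgroup. This defines an additive map $\mu$ that kills $\mathfrak r$ and has the stated values. The dimension bound also follows from Lemma \ref{Lem induction}(2).

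Since $\mathfrak r$ is an ideal, it suffices to check multiplicativity on standard quotients. A product of two standard quotients is a standard quotient, so this is Lemma \ref{Lem product}.
\end{proof}

Composing $\mu$ with $\Z[\Conf]\to\Z[\Mat]$ proves Theorem \ref{thm measure}. For Theorem \ref{thm main}, we use the following specialisations.

\begin{Cor}\label{Cor nu}
Let $T$ be a connected configuration. There is a ring homomorphism $\nu_T\colon\KV\to\Z[z]$ such that
\[
\nu_T([Y])=z^{|P_T(k(Y))|}
\]
whenever $Y$ is a smooth proper variety or a standard quotient, and such that $\nu_T([W])\in\Z$ whenever $\dim W<\dim T$.
\end{Cor}

\begin{proof}
By Lemma \ref{Lem count}(2), the map $[\Gamma]\mapsto z^{n_T(\Gamma)}$ is a ring homomorphism $\Z[\Conf]\to\Z[z]$. Compose it with $\mu$. The last statement holds because $n_T(S,T')=0$ if $\dim T'<\dim T$.
\end{proof}

\section{Matroids of liftable varieties}\label{Sec lift}

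We now show that certain configurations never occur on a variety that lifts. The input is the following theorem, whose proof rests on the Siu--Beauville characterisation of irrational pencils by the fundamental group.

\begin{Thm}[{\cite[Thm.~2.1]{vDdB}}]\label{Thm pencil}
Let $R$ be a DVR of characteristic $0$ with algebraically closed residue field, and let $\mathcal Y$ be smooth and proper over $R$, with special fibre $Y$. Let $\phi\colon Y\to B$ be a morphism to a smooth projective curve of genus at least $2$, with $\phi_*\mathcal O_Y=\mathcal O_B$. After a generically finite extension of $R$, there are a smooth proper curve $\mathcal B$ over $R$ and a morphism $\mathcal Y\to\mathcal B$ whose special fibre is the composite of $\phi$ with a purely inseparable morphism $B\to\mathcal B_0$.
\end{Thm}

\begin{proof}[Proof of Theorem \ref{thm matroid}]
Let $a_1,\ldots,a_r\colon Y\to C$ represent the elements of $P(k(Y))$, and let $\mathcal Y\to\Spec R$ be a lift. Extending $k$ does not change the matroid of the $a_i$, so we may assume that $R$ has residue field $k$.

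Let $Y\to B_i\to C$ be the Stein factorisation of $a_i$. Then $B_i$ is a smooth projective curve of genus at least $2$. After extending $R$, Theorem \ref{Thm pencil} gives morphisms $\psi_i\colon\mathcal Y\to\mathcal B_i$. For $I\subseteq\{1,\ldots,r\}$, consider the product over $R$
\[
\psi_I\colon\mathcal Y\to\mathcal B_I=\prod_{i\in I}\mathcal B_i.
\]
The maps $B_i\to C$ and $B_i\to\mathcal B_{i,0}$ are finite and surjective. So $I$ is independent in $M(Y)$ if and only if $\psi_I$ is surjective on special fibres.

The image of $\psi_I$ is closed and irreducible, and it meets the generic fibre. The scheme $\mathcal B_I$ is integral, and its special fibre is a prime divisor. So if the image contains the special fibre, it is all of $\mathcal B_I$. The same is true if the image contains the generic fibre, which is dense. Hence $I$ is independent if and only if $\psi_I$ is surjective on generic fibres.

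Let $K$ be the fraction field of $R$, and let $E$ be the function field of $\mathcal Y_K$. Let $w_i\in E$ be the pullback of a nonconstant rational function on $\mathcal B_{i,K}$. We have shown that $I$ is independent if and only if the $w_i$ for $i\in I$ are algebraically independent over $K$. In characteristic $0$, this holds if and only if the $dw_i\in\Omega_{E/K}$ are linearly independent (as in \cite{Ing}). Thus the vectors $dw_i$ represent $M(Y)$ over $E$.
\end{proof}

We will combine this with von Staudt's construction of addition.

\begin{Lemma}\label{Lem Staudt}
For $d\geq3$, the matroid of the points of $\PP^{d-1}(\F_p)$ is connected, and it is not representable over any field of characteristic $0$.
\end{Lemma}

\begin{proof}
Any two points lie in a circuit, formed with a third point of the line through them. This gives connectedness.

For the second statement we may assume $d=3$. A representation over a field $E$ is an injection $\PP^2(\F_p)\to\PP^2(E)$ preserving collinearity and non-collinearity. We may assume that it respects the coordinate points $e_1,e_2,e_3$ and the point $o=(1:1:1)$. In either plane, define
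\[
v=e_1e_2\cap e_3o,\qquad A_0=e_3,\qquad A'_{j+1}=A_jv\cap e_1o,\qquad A_{j+1}=A'_{j+1}e_2\cap e_1e_3,
\]
where juxtaposition denotes the line through two points. Then $v=(1:1:0)$, $A'_j=(j:1:1)$, and $A_j=(j:0:1)$. The injection respects these constructions, so $A_p=A_0$ in $\PP^2(E)$. Hence $p=0$ in $E$.
\end{proof}

\section{The examples}\label{Sec examples}

From now on, let $C$ be the Fermat curve of degree $p^2+1$. It is defined over $\F_p$, has genus at least $2$, and is supersingular \cite{SK}. For each $d\geq2$, we give a connected configuration $T$ of dimension $d$ and a smooth projective $d$-fold $X$ with $P_T(k(X))\neq\varnothing$. Both are constructed over $\bar\F_p$ and then base changed to $k$.

\begin{Con}\label{Con high}
Let $d\geq3$. For each $v\in\PP^{d-1}(\F_p)$, choose a representative $(v_1,\ldots,v_d)\in\F_p^d$, and put
\[
\ell_v=v_1x_1+\ldots+v_dx_d\in\bar\F_p(x_1,\ldots,x_d).
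\]
Choose a finite morphism $\pi\colon C\to\PP^1$. Over a finite extension $K$ of $\bar\F_p(x_1,\ldots,x_d)$, there are points $a_v\in C(K)$ with $\pi(a_v)=\ell_v$. By de Jong's theorem, we may enlarge $K$ so that it is the function field of a smooth projective $d$-fold $X$. Let $T$ be the locus of $(a_v)_v$.

Linear forms are algebraically independent exactly when they are linearly independent. Hence $T$ is a configuration of dimension $d$, and its matroid is that of $\PP^{d-1}(\F_p)$. It is connected by Lemma \ref{Lem Staudt}.
\end{Con}

For $d=2$, we use the following surface.

\begin{Thm}[{\cite[Constr.~6.1 and Thm.~6.3]{vDdB}}]\label{Thm surface}
Let $C$ be a supersingular curve of genus at least $2$ over $\bar\F_p$. There is a smooth connected ample divisor $X\subseteq C^3$ with the following property. For every field extension $k'$ of $\bar\F_p$, no smooth proper $k'$-variety with a dominant rational map to $X_{k'}$ lifts to characteristic $0$.
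\end{Thm}

\begin{Con}\label{Con surface}
Let $d=2$. Take $X$ as in Theorem \ref{Thm surface}, and put $T=X\subseteq C^3$. Since $X$ is ample, it surjects onto any two factors. So $T$ is a configuration whose matroid is a circuit with three elements, and in particular it is connected. The three projections give an element of $P_T(k(X))$.
\end{Con}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $X$ and $T$ be as in Construction \ref{Con high} or Construction \ref{Con surface}, and let $\nu=\nu_T$ be given by Corollary \ref{Cor nu}. Then (2) and (3) hold.

For (1), we have to show that $P_T(k(Y))$ is empty. A dominant rational map $Y'\dashrightarrow Y$ induces an injection $P_T(k(Y))\to P_T(k(Y'))$, so we may assume that $Y$ itself lifts. Suppose that $a\colon Y\to C^r$ represents a tuple of type $T$.

If $d\geq3$, then the matroid of $\PP^{d-1}(\F_p)$ is a restriction of $M(Y)$. This contradicts Theorem \ref{thm matroid} and Lemma \ref{Lem Staudt}.

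If $d=2$, write $a(Y)=F^eT$ with $e\in\Z^3$. Choose $j\geq\max(e_1,e_2,e_3,1)$ such that $T\subseteq C^3$ is defined over $\F_{p^j}$. Composing the $i$-th entry of $a$ with $F^{j-e_i}$ gives a morphism with image $F^{(j,j,j)}T=T$. So $Y$ surjects onto $X$, contradicting Theorem \ref{Thm surface}. This proves (1).

By (1) and (2), we have $\nu(\Lambda_d)=\Z$ and $\nu(\LL)=\nu([\PP^1])-1=0$. The final statements follow, because $z^m$ is not integral over $\Z$ and has no nonzero multiple in $\Z$.
\end{proof}

\begin{Rmk}
The same proof gives $\nu([Y/G])=1$ for every finite quotient of a smooth projective variety $Y$ that lifts, whether or not the action lifts. So the conclusion is unchanged if we add all such quotients to $\Lambda$. This includes Serre's examples and the symmetric powers of liftable projective varieties.
\end{Rmk}

\begin{Rmk}
The answer to Question \ref{Q} is also negative over an arbitrary field $k_0$ of characteristic $p$, if we allow varieties that are not geometrically connected. Indeed, choose a model of $X$ over a finite extension of $k_0$, and view it as a smooth projective $k_0$-scheme; the extension can be taken separable because $X$ is defined over a finite field. Over $\bar k_0$, this scheme is a disjoint union of smooth projective varieties, one of which is $X$. So $\nu$ takes a nonconstant value on it.
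\end{Rmk}

\begin{Rmk}
The measure $\mu$ kills $\LL$. Our argument therefore does not decide whether $[X]$ lies in the image of $\Lambda[\LL^{-1}]$ in $\KV[\LL^{-1}]$, nor whether the Chow motive of $X$ is a summand of that of a variety that lifts.
\end{Rmk}

\end{document}
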